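\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\bC}{\boldsymbol{C}}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\sh}{\mathbin{\sqcup\mkern-3.2mu\sqcup}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Ker}{Ker}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\title[Double shuffle relations in positive characteristic]{Double shuffle relations for Thakur's multiple zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a second product, the {\em shuffle product}, for Thakur's multiple zeta values. It is commutative, associative and defined over $\FF_p[\theta]$, and it is the multiplication law of a linearly independent family of iterated sums. Among the products that arise from monomial deformations of these sums, it is the only alternative to the harmonic product. We prove the analogue of the conjecture of Ihara, Kaneko and Zagier: the regularised double shuffle relations span all the linear relations among Thakur's multiple zeta values. It is enough to multiply by the first $q$ zeta values, and none of them can be omitted.
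\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix a prime $p$ and a power $q$ of $p$, and put $A=\FF_q[\theta]$, $K=\FF_q(\theta)$ and $K_\infty=\FF_q((1/\theta))$. To positive integers $n_1,\ldots,n_r$, Thakur \cite{THA0} attached the {\em multiple zeta value}
$$\zeta_A(n_1,\ldots,n_r)=\sum_{\substack{a_1,\ldots,a_r\in A\text{ monic}\\ \deg a_1>\cdots>\deg a_r}}\frac{1}{a_1^{n_1}\cdots a_r^{n_r}}\in K_\infty,$$
of {\em weight} $n_1+\cdots+n_r$ and {\em depth} $r$. Let $\bC$ be the $K$-vector space with basis the symbols $[n_1,\ldots,n_r]$, $r\geq0$. We regard $\zeta_A$ as a linear map on $\bC$ sending the empty symbol to $1$. By the work of Thakur \cite{THA2} and Chen \cite{CHE}, this map is multiplicative for an explicit product $\odot$ on $\bC$, the {\em harmonic} (or $q$-shuffle) product. Its image $\mathcal{Z}$ is therefore a $K$-algebra.

Much is known about $\mathcal{Z}$. Chang \cite{CHA} showed that it is graded by the weight. After the work of Ngo Dac \cite{NGO}, a basis was obtained by Chang, Chen and Mishiba \cite{CCM} and by Im, Kim, Le, Ngo Dac and Pham \cite{IKLNP}. The linear relations are generated from a single identity of Thakur by operators introduced by Todd \cite{TOD}; see \cite{CCM} and Hu \cite{HU}. Lai \cite{LAI} proved that $\mathcal{Z}$ is a polynomial algebra.

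For the real multiple zeta values, the expected description of the relations is of another kind. These numbers obey two product formulas, one coming from series and the other from iterated integrals. Ihara, Kaneko and Zagier \cite{IKZ} conjecture that the comparison of the two, suitably regularised, gives every relation. This description has had no counterpart in positive characteristic, for lack of a second product. Gezmi\c{s} and Pellarin \cite{GP} took this absence as their starting point. They proposed a partial substitute, built on their trivial multiple zeta values in Tate algebras, and used it to recover Todd's relations of weight at most $q+2$.

In this paper we construct a second product and prove the analogue of the conjecture of Ihara, Kaneko and Zagier for it (Theorem C). There are three ingredients.

\subsubsection*{First ingredient}
We pass from sums over polynomials to sums over degrees. Let $\hh=K\langle y_1,y_2,\ldots\rangle$ be the free associative algebra, with $y_n$ of weight $n$. Put $l_d=(\theta-\theta^q)\cdots(\theta-\theta^{q^d})$ and
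\begin{equation}\label{def-h}
h(y_{n_1}\cdots y_{n_r})(N)=\sum_{N\geq d_1\geq\cdots\geq d_r\geq0}\frac{1}{l_{d_1}^{n_1}\cdots l_{d_r}^{n_r}},\qquad N\geq0.
\end{equation}
These sequences multiply according to the usual harmonic product $*$ of sums with weak inequalities. There is an isomorphism $\alpha:(\bC,\odot)\rightarrow(\hh,*)$ which turns the partial sums of $\zeta_A$ into the sums (\ref{def-h}). It is due to Im, Kim and Ngo Dac \cite{IKN} and to Hu \cite{HU}, and we recall it in \S\ref{multiple-sums}. Thus $\odot$ and $*$ are one product written in two bases, and comparing them gives no relation.

\subsubsection*{Second ingredient}
The classical shuffle product is the multiplication law of a family of functions which deform the multiple zeta values and are linearly independent. We look for such a family by inserting variables in the summands, as is done for the multiple polylogarithms of \cite{CHA,GP}. Let $t_0,t_1,\ldots$ be indeterminates. For a map $f:\NN^*\rightarrow\NN$, define a linear map $H_f$ from $\hh$ to the algebra of sequences in $K[t_0,t_1,\ldots]$ by
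$$H_f(y_{n_1}\cdots y_{n_r})(N)=\sum_{N\geq d_1\geq\cdots\geq d_r\geq0}\frac{t_{d_1}^{f(n_1)}\cdots t_{d_r}^{f(n_r)}}{l_{d_1}^{n_1}\cdots l_{d_r}^{n_r}}.$$
Setting every $t_d$ equal to $1$ gives back $h$. The choice $f(n)=n$ leads to the product $*$. We choose instead
$$\kappa(n)=\left\lfloor\frac{n-1}{q}\right\rfloor,\qquad H:=H_\kappa.$$
Put $D=\theta^q-\theta$. The next result is proved in \S\ref{shuffle-product}.

\medskip

\noindent{\bf Theorem A.} {\em The map $H$ is injective and its image is closed under multiplication. The product $\sh$ on $\hh$ defined by $H(u\sh v)=H(u)H(v)$ is commutative, associative and graded by the weight. Its structure constants lie in $\FF_p[D]$ and are given by the recursion {\rm(\ref{R1})--(\ref{R3})}.}

\medskip

We call $\sh$ the {\em shuffle product} and transport it to $\bC$ by $\alpha$. We then have the {\em double shuffle relations}
$$\zeta_A(u\odot v)=\zeta_A(u)\zeta_A(v)=\zeta_A(u\sh v),\qquad u,v\in\bC.$$
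The two products first differ in weight $q+1$, where for example
\begin{align*}
[1]\odot[q]&=[q+1]+[q,1]+[2,q-1]+[1,q],\\
[1]\sh[q]&=[q+1]+[q,1]+(1-D)[2,q-1]-D[1,1,q-1].
\end{align*}
The reason why $\sh$ exists is that the sequence $l_N^{-q}$ is itself a combination of sums (\ref{def-h}). Hence the $q$ summands $l_d^{-1},\ldots,l_d^{-q}$ suffice to write every iterated sum, much as two differential forms suffice over the real numbers. The exponent $\kappa$ is forced on us, as we show in \S\ref{uniqueness}.

\medskip

\noindent{\bf Theorem B.} {\em The map $H_f$ is injective with image closed under multiplication if and only if there is an integer $c\geq1$ such that $f(n)=cn$ for all $n$, or $f(n)=c\kappa(n)$ for all $n$. The resulting product on $\hh$ is $*$ in the first case and $\sh$ in the second.}

\subsubsection*{Third ingredient}
In \cite{IKZ} one regularises by setting to zero the shuffle multiples of the divergent value $\zeta(1)$. Here the corresponding element is
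$$\varrho=[q]+D[1,q-1]\in\bC.$$
Its partial sums are the boundary terms $l_N^{-q}$, and $\zeta_A(\varrho)=0$ is the identity of Thakur \cite{THA1} mentioned above. Our main result, proved in \S\ref{double-shuffle}, is the following.

\medskip

\noindent{\bf Theorem C.} {\em The kernel of $\zeta_A:\bC\rightarrow K_\infty$ is spanned over $K$ by the elements
$$u\odot[b]-u\sh[b]\quad(1\leq b\leq q)\qquad\text{and}\qquad\varrho\sh u,$$
where $u$ runs through $\bC$. In every sufficiently large weight, none of these $q+1$ families can be omitted.}

\medskip

This is sharper than the direct analogue of \cite{IKZ}, because the second factor runs through a finite set. A refinement of this kind is conjectured over the real numbers in \cite{KNT}. We also determine what the double shuffle relations give without regularisation. Following \cite{TOD,HU}, call a relation {\em fixed} if it holds for the partial sums over $\deg a_1\leq N$, for every $N\geq0$.

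\medskip

\noindent{\bf Theorem D.} {\em The ideal of $(\bC,\odot)$ generated by the elements $u\odot v-u\sh v$ is the space of all fixed relations. The algebra $\mathcal{Z}$ is the quotient of $(\bC,\odot)$ by this ideal and the single element $\varrho$.}

\subsubsection{Remark}
The space of relations was already known through Todd's operators, and Hu \cite{HU} had determined the fixed relations. What is new here is the product $\sh$, its characterisation, and the description of both spaces by double shuffle. The summation by parts behind (\ref{R3}) is the one that underlies Todd's operators, Ngo Dac's algorithm \cite{NGO} and the relations of \cite{IKN}, which are called carry relations in \cite{HHLL,LAI}. We prove no new transcendence result: our only diophantine input is Theorem \ref{basis} below. We do not have a geometric origin for $\sh$ comparable to the fundamental group of the line minus three points.

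\subsection{General notation}
\begin{itemize}
\item $\NN=\ZZ_{\geq0}$ and $\NN^*=\ZZ_{>0}$.
\item $l_0=1$, $l_d=(\theta-\theta^{q^d})l_{d-1}$, and $D=-l_1$.
\item $\langle n\rangle=n-q\kappa(n)\in\{1,\ldots,q\}$. A pair $(m,n)$ {\em carries} if $\langle m\rangle+\langle n\rangle>q$.
\item A {\em word} is a monomial of $\hh$; the empty word is $1$. Juxtaposition denotes concatenation. A word is {\em small} if all its letters belong to $\{y_1,\ldots,y_q\}$.
\item Every multiple sum attached to an empty word or tuple is equal to $1$.
\end{itemize}

\section{Multiple sums and the harmonic product}\label{multiple-sums}

This section collects known results in the form in which we use them.

\subsection{The harmonic product in two bases}
The product $\odot$ has the empty symbol as unit and is defined by
\begin{align*}
[m,u]\odot[n,v]={}&[m,u\odot[n,v]]+[n,[m,u]\odot v]+[m+n,u\odot v]\\
&+\sum_{\substack{0<j<m+n\\ q-1\mid j}}\Delta^j_{m,n}\,[m+n-j,[j]\odot(u\odot v)],
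\end{align*}
where $\Delta^j_{m,n}=(-1)^{m-1}\binom{j-1}{m-1}+(-1)^{n-1}\binom{j-1}{n-1}$ and the brackets are extended linearly (see \cite[\S2]{CCM}). The product $*$ on $\hh$ has unit $1$ and is defined by
\begin{equation}\label{star}
y_mu*y_nv=y_m(u*y_nv)+y_n(y_mu*v)-y_{m+n}(u*v).
\end{equation}
For $u\in\bC$, let $S_{\leq N}(u)\in K$ be the partial sum of $\zeta_A(u)$ over $\deg a_1\leq N$.

\begin{Proposition}[cf. {\cite[\S3]{IKN}}, {\cite[\S2]{HU}}]\label{transfer}
There is an isomorphism of graded algebras $\alpha:(\bC,\odot)\rightarrow(\hh,*)$, defined over $\FF_p$, such that $S_{\leq N}(u)=h(\alpha(u))(N)$ for all $u$ and $N$. It satisfies $\alpha([b])=y_b$ for $1\leq b\leq q$ and $\alpha([1,q-1])=y_1y_{q-1}-y_q$.
\end{Proposition}

\begin{proof}
We include a short proof. Let $e_0,e_1,\ldots$ be indeterminates, let $V_d$ be the $\FF_q$-span of $e_0,\ldots,e_{d-1}$, and put
$$s_d(n)=\sum_{a\in e_d+V_d}a^{-n},\qquad s_{\leq N}([n_1,\ldots,n_r])=\sum_{N\geq d_1>\cdots>d_r\geq0}s_{d_1}(n_1)\cdots s_{d_r}(n_r).$$
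Sum the partial fraction identity
$$\frac{1}{a^mb^n}=\sum_{\substack{i+j=m+n\\ i,j>0}}\left(\frac{(-1)^n\binom{j-1}{n-1}}{a^i(a-b)^j}+\frac{(-1)^{j-m}\binom{j-1}{m-1}}{b^i(a-b)^j}\right)$$
over the pairs of distinct $a,b\in e_d+V_d$. This gives Chen's formula \cite{CHE}
$$s_d(m)s_d(n)=s_d(m+n)+\sum_{\substack{0<j<m+n\\ q-1\mid j}}\Delta^j_{m,n}s_d(m+n-j)\sum_{k<d}s_k(j).$$
Hence $s_{\leq N}$ is multiplicative for $\odot$.

The polynomial $E_d(z)=z\prod_{0\neq a\in V_d}(1-z/a)$ is $\FF_q$-linear with derivative $1$. Put $x_d=s_d(1)=1/E_d(e_d)$. The $x_d$ are algebraically independent, because $x_d\in\FF_q(e_0,\ldots,e_d)$ depends on $e_d$. Logarithmic differentiation and a comparison of zeros give
$$\sum_{n\geq1}s_d(n)z^{n-1}=\frac{x_d}{1-x_dE_d(z)},\qquad E_{d+1}=E_d-x_d^{q-1}E_d^q.$$
By the second formula, the coefficient of $z^{q^i}$ in $E_d$ is
$$(-1)^i\sum_{d>d_1>\cdots>d_i\geq0}x_{d_1}^{q-1}x_{d_2}^{q(q-1)}\cdots x_{d_i}^{q^{i-1}(q-1)}.$$
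The first formula then shows that $s_d(n)=x_d^n+\sum_{0<m<n}x_d^mg_{n,m}(x_0,\ldots,x_{d-1})$. Here $g_{n,m}$ is a quasi-symmetric function over $\FF_p$ of degree $n-m$, independent of $d$, and zero if $n\leq q$.

By induction on the depth, $s_{\leq N}([n_1,\ldots,n_r])$ is a quasi-symmetric function of $x_0,\ldots,x_N$ which does not depend on $N$. It equals $\sum_{d_1>\cdots>d_r}x_{d_1}^{n_1}\cdots x_{d_r}^{n_r}$ plus sums of the same shape with lexicographically smaller exponents, and these extra terms are absent if all $n_i\leq q$. So these functions form a basis of the quasi-symmetric functions. The sums $\sum_{d_1\geq\cdots\geq d_r}x_{d_1}^{n_1}\cdots x_{d_r}^{n_r}$, indexed by the words $y_{n_1}\cdots y_{n_r}$, form another basis, and they multiply by (\ref{star}). Let $\alpha$ be the change of basis. The specialisation $e_d=\theta^d$ sends $s_{\leq N}$ to $S_{\leq N}$, and it sends $x_d$ to $1/l_d$ by Carlitz's formula \cite[\S5.9]{THA0}.
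\end{proof}

We write $L(u)=\lim_{N\rightarrow\infty}h(u)(N)\in K_\infty$ for $u\in\hh$, so that $\zeta_A=L\circ\alpha$.

\subsection{The basis theorem}
For a tuple $\bn=(n_1,\ldots,n_r)$ of positive integers and $-1\leq a<b\leq\infty$, put
$$\sigma_{\bn}(b,a)=\sum_{b>d_1>\cdots>d_r>a}l_{d_1}^{-n_1}\cdots l_{d_r}^{-n_r},\qquad\Li(\bn)=\sigma_{\bn}(\infty,-1).$$
Call $\bn$ {\em reduced} if none of its entries is divisible by $q$. The empty tuple is reduced.

\begin{Theorem}[\cite{CHA}, \cite{CCM}, \cite{IKLNP}]\label{basis}
The algebra $\mathcal{Z}$ is the direct sum of the spaces $\mathcal{Z}_w$ spanned by the multiple zeta values of weight $w$. The elements $\Li(\bn)$ with $\bn$ reduced of weight $w$ form a $K$-basis of $\mathcal{Z}_w$. Thus $\delta_w=\dim_K\mathcal{Z}_w$ satisfies
$$\sum_{w\geq0}\delta_wx^w=\frac{1-x^q}{1-x-\cdots-x^q}.$$
\end{Theorem}

Note that $\delta_w$ is also the number of small words of weight $w$ which do not begin with $y_q$.

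\section{The shuffle product}\label{shuffle-product}

We define $\sh$ by a recursion, check that it computes products of the sums $H(u)$, and then prove that $H$ is injective. Put $\omega_n(d)=t_d^{\kappa(n)}l_d^{-n}$, so that
$$H(y_nu)(N)=\sum_{d=0}^N\omega_n(d)H(u)(d).$$
Let $\Lambda$ be the sequence $N\mapsto l_N^{-q}$. From the definition of $\kappa$,
\begin{equation}\label{omega-product}
\omega_m\omega_n=\begin{cases}\omega_{m+n-q}\,\Lambda&\text{if $(m,n)$ carries,}\\ \omega_{m+n}&\text{otherwise.}\end{cases}
\end{equation}

\subsection{A formula for power sums}
The following is the finite form of Thakur's identity \cite{THA1}.

\begin{Lemma}\label{thakur}
For $d\geq1$ we have $l_{d-1}^{-q}=-D\,l_d^{-1}H(y_{q-1})(d-1)$.
\end{Lemma}

\begin{proof}
For $i\geq1$ we have
$$\frac{l_{i+1}}{l_i^q}-\frac{l_i}{l_{i-1}^q}=l_i^{1-q}\left((\theta-\theta^{q^{i+1}})-(\theta-\theta^{q^i})^q\right)=-D\,l_i^{1-q}.$$
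Since $l_1/l_0^q=-D$, summing gives $l_d/l_{d-1}^q=-D\sum_{i=0}^{d-1}l_i^{1-q}$.
\end{proof}

\subsection{The recursion}
We define together a bilinear product $\sh$ on $\hh$, a linear operator $T$ on $\hh$, and linear operators $m\triangleleft$ ($m\geq1$) on the span of the non-empty words. We set $1\sh u=u\sh1=u$ and
\begin{align}
y_mu\sh y_nv&=y_m(u\sh y_nv)+y_n(y_mu\sh v)-m\triangleleft\big(y_n(u\sh v)\big),\label{R1}\\
m\triangleleft(y_nu)&=\begin{cases}y_{m+n-q}\,T(u)&\text{if $(m,n)$ carries,}\\ y_{m+n}u&\text{otherwise,}\end{cases}\label{R2}\\
T(u)&=y_qu+D\big(y_1(y_{q-1}\sh u)-1\triangleleft(y_{q-1}\sh u)\big).\label{R3}
\end{align}
This is a recursion on the weight $w$ of the result. Indeed, (\ref{R2}) uses only values of $T$ of weight less than $w$. The rules (\ref{R1}) and (\ref{R3}) use only (\ref{R2}) and shuffle products of weight less than $w$. All the coefficients lie in $\FF_p[D]$.

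\begin{Proposition}\label{multiplicative}
For $u,v\in\hh$ we have $H(u\sh v)=H(u)H(v)$ and $H(T(u))=\Lambda H(u)$.
\end{Proposition}

\begin{proof}
We follow the recursion and prove at the same time that
\begin{equation}\label{triangle}
H\big(m\triangleleft(y_nu)\big)(N)=\sum_{d=0}^N\omega_m(d)\omega_n(d)H(u)(d).
\end{equation}
In a given weight, (\ref{triangle}) follows from (\ref{omega-product}) and the formula for $T$ in lower weight.

Write $H(y_mu)H(y_nv)$ as a sum over the two outer indices $d$ and $e$. It is the sum over $d\geq e$, plus the sum over $e\geq d$, minus the sum over $d=e$. By induction and (\ref{triangle}), these are the images under $H$ of the three terms of (\ref{R1}).

Finally let $P=y_{q-1}\sh u$, so that $H(P)=H(y_{q-1})H(u)$ by induction. Telescoping and Lemma \ref{thakur} give
\begin{align*}
l_N^{-q}H(u)(N)&=\sum_{d=0}^Nl_d^{-q}H(u)(d)-\sum_{d=1}^Nl_{d-1}^{-q}H(u)(d-1)\\
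&=H(y_qu)(N)+D\sum_{d=1}^N\omega_1(d)H(P)(d-1).
\end{align*}
The element $P$ is a combination of non-empty words $y_nv$. For such a word, the difference $H(y_nv)(d)-\omega_n(d)H(v)(d)$ equals $H(y_nv)(d-1)$ if $d\geq1$ and vanishes if $d=0$. By (\ref{triangle}), the last sum is therefore $H(y_1P-1\triangleleft P)(N)$. This agrees with (\ref{R3}).
\end{proof}

\subsection{Linear independence}\label{independence}
We need a larger family of sums. For $k\geq0$ and $n\geq1$ put $\omega_{k,n}(d)=t_d^kl_d^{-qk-n}$. An {\em array} is a finite list of such pairs, $\ba=((k_1,n_1),\ldots,(k_r,n_r))$. Its {\em weight} is $\sum_i(qk_i+n_i)$. Its {\em pattern} is the list $(k_1,\ldots,k_r)$ with the zeros removed. Put
$$H^{\geq}(\ba)(N)=\sum_{N\geq d_1\geq\cdots\geq d_r\geq0}\omega_{k_1,n_1}(d_1)\cdots\omega_{k_r,n_r}(d_r),$$
and define $H^>(\ba)$ in the same way, summing over $N\geq d_1>\cdots>d_r\geq0$. We identify the letter $y_n$ with the pair $(\kappa(n),\langle n\rangle)$. The words are then the arrays with all $n_i\leq q$, and $H^\geq$ agrees with $H$ on them.

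\begin{Lemma}\label{pattern}
For every array $\ba$, the sequence $H^\geq(\ba)$ is a linear combination of the $H(u)$, where $u$ runs through the words with the same weight and pattern as $\ba$.
\end{Lemma}

\begin{proof}
If $m\leq q$, the first letter on the right of (\ref{R2}) has the same value of $\kappa$ as $y_n$. By induction along the recursion, the operators $m\triangleleft$ and $y_m\sh$ for $m\leq q$, and the operator $T$, preserve patterns.

Now write $\ba=((k,b+qj),\ba')$ with $1\leq b\leq q$ and $j\geq0$. By induction on the length, $H^\geq(\ba')=H(v)$, where $v$ is a combination of words with the weight and pattern of $\ba'$. Since $\omega_{k,b+qj}=\omega_{qk+b}\Lambda^j$, Proposition \ref{multiplicative} gives $H^\geq(\ba)=H(y_{qk+b}T^j(v))$.
\end{proof}

Call an array {\em reduced} if it contains no pair $(0,n)$ with $q\mid n$.

\begin{Lemma}\label{free-family}
The sequences $\Lambda^jH^>(\ba)$, with $j\geq0$ and $\ba$ reduced, are linearly independent over $K$.
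\end{Lemma}

\begin{proof}
Fix an integer $a\geq-1$. Cutting the summation at $a$ gives
$$\Li(\bn)=\sum_{\bn=(\bn',\bn'')}\sigma_{\bn'}(\infty,a)\,\sigma_{\bn''}(a+1,-1),$$
and the second factors lie in $K$. So the tails $\sigma_{\bn}(\infty,a)$, with $\bn$ reduced of weight at most $w$, span a space containing all the $\Li(\bn)$ with the same indices. By Theorem \ref{basis} these tails are linearly independent over $K$. We deduce the following statement.

\smallskip

$(\ast)$ {\em Let $(\varepsilon_b)$ be a sequence in $K^\times$ tending to $0$ in $K_\infty$. Then no non-trivial $K$-linear combination of the quantities $\varepsilon_b^j\sigma_{\bn}(b,a)$, with $j\geq0$ and $\bn$ reduced, vanishes for all large $b$.}

\smallskip

\noindent Indeed, divide such a combination by the smallest power of $\varepsilon_b$ that occurs in it and let $b\rightarrow\infty$. This yields a non-trivial relation among the tails.

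Consider now a linear relation among the $\Lambda^jH^>(\ba)$. Arrays with different patterns involve different monomials in the $t_d$, because the inequalities are strict. We may thus assume that all the arrays have the same pattern $(k_1,\ldots,k_s)$. Write
$$\ba=(\bn_0,(k_1,m_1),\bn_1,\ldots,(k_s,m_s),\bn_s),$$
where each $\bn_i$ is a reduced tuple, standing for a list of pairs $(0,n)$. Let $b_0>\cdots>b_s>b_{s+1}=-1$ with $b_0\geq1$. The coefficient of $\prod_{i=1}^s(t_{b_i}l_{b_i}^{-q})^{k_i}$ in $(\Lambda^jH^>(\ba))(b_0-1)$ is
$$l_{b_0-1}^{-qj}\,\sigma_{\bn_0}(b_0,b_1)\prod_{i=1}^sl_{b_i}^{-m_i}\sigma_{\bn_i}(b_i,b_{i+1}).$$
Fix $b_1,\ldots,b_s$ and apply $(\ast)$ to the variable $b_0$. For each pair $(j,\bn_0)$ we obtain a relation among the products over $1\leq i\leq s$, valid for all $b_1>\cdots>b_s\geq0$. Next apply $(\ast)$ to $b_1$, with $\varepsilon_b=l_b^{-1}$, to separate the pairs $(m_1,\bn_1)$. Continuing up to $b_s$, we find that every coefficient of the relation is zero.
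\end{proof}

\begin{proof}[Proof of Theorem A]
We have $\omega_{k,n}\omega_{k',n'}=\omega_{k+k',n+n'}$. By inclusion and exclusion, $H^>(\ba)$ is a combination of sums $H^\geq$ of the same weight. Let $\hh_w$ be the part of weight $w$ of $\hh$. By Lemma \ref{pattern} and Proposition \ref{multiplicative}, the space $H(\hh_w)$ contains every $\Lambda^jH^>(\ba)$ with $\ba$ of weight $w-qj$.

We count those with $\ba$ reduced. The pairs allowed in a reduced array have the generating series
$$\phi(x)=\frac{x}{(1-x)(1-x^q)}-\frac{x^q}{1-x^q}.$$
So the couples $(j,\ba)$ have the generating series
$$\frac{1}{(1-x^q)(1-\phi(x))}=\frac{1-x}{1-2x}=\sum_{w\geq0}\dim(\hh_w)\,x^w.$$
By Lemma \ref{free-family}, $H$ is injective on each $\hh_w$ and the sum of the spaces $H(\hh_w)$ is direct. Hence $H$ is injective. The other assertions follow from Proposition \ref{multiplicative}.
\end{proof}

\begin{Corollary}\label{relations-hold}
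For $u,v\in\hh$ we have $h(u*v)=h(u\sh v)$, $T(u)=\alpha(\varrho)\sh u$ and $L(T(u))=0$.
\end{Corollary}

\begin{proof}
Setting all $t_d=1$ in Proposition \ref{multiplicative} gives $h(u\sh v)=h(u)h(v)=h(u*v)$. It also gives $h(T(u))=\Lambda h(u)$, which tends to $0$. By (\ref{R3}) and Proposition \ref{transfer},
$$T(1)=y_q+D(y_1y_{q-1}-y_q)=\alpha(\varrho).$$
The elements $T(u)$ and $T(1)\sh u$ have the same image under $H$, so they are equal.
\end{proof}

\subsubsection{Remark: polylogarithms in one variable}
Put $t_d=X^{q^d}$ and let $N\rightarrow\infty$. Then $H(y_{n_1}\cdots y_{n_r})$ converges, in the Tate algebra in $X$, to the Carlitz multiple star polylogarithm
$$\sum_{d_1\geq\cdots\geq d_r\geq0}\frac{X^{\kappa(n_1)q^{d_1}+\cdots+\kappa(n_r)q^{d_r}}}{l_{d_1}^{n_1}\cdots l_{d_r}^{n_r}}.$$
As in the classical theory, these functions of one variable multiply by the shuffle product, and their values at $X=1$ also multiply by the harmonic product.

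\section{Double shuffle relations}\label{double-shuffle}

For $1\leq b\leq q$ put $\partial_b(u)=u*y_b-u\sh y_b$. In this section we prove the next result and deduce Theorems C and D from it.

\begin{Theorem}\label{main}
The following properties hold.
\begin{enumerate}
\item $\Ker(L)=T(\hh)+\partial_1(\hh)+\cdots+\partial_q(\hh)$.
\item $\Ker(h)$ is spanned by the elements $\partial_q(u)*v$ with $u,v\in\hh$.
\end{enumerate}
\end{Theorem}

\subsection{Reduction modulo $D$}
In the basis of words, all our operations have coefficients in $\FF_p[D]$. Setting $D=0$, we obtain operations on $\bar\hh=\FF_p\langle y_1,y_2,\ldots\rangle$, which we denote by the same symbols. In $\bar\hh$ we have
$$T(u)=y_q\sh u=y_qu$$
by (\ref{R3}) and Corollary \ref{relations-hold}. Put
$$r_m=y_my_q-y_{m+q}\quad(m\geq1),\qquad J=\sum_{m\geq1}\bar\hh\,r_m\,\bar\hh,\qquad I=J+y_q\bar\hh.$$
For concatenation, $J$ is a two-sided ideal and $I$ is a right ideal. We have
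\begin{equation}\label{mod-J}
y_{m+qk}\equiv y_my_q^k\pmod J,\qquad m\geq1,\ k\geq0.
\end{equation}
Hence the small words span $\bar\hh/J$, and those not beginning with $y_q$ span $\bar\hh/I$.

\begin{Lemma}\label{derivation}
On $\bar\hh$, the map $\partial_b$ is a derivation for concatenation. It sends $y_n$ to $r_{n+b-q}$ if $(n,b)$ carries, and to $0$ otherwise. In particular $\partial_b(\bar\hh)\subset J$, $\partial_b(y_q)=r_b$, and
\begin{equation}\label{partial-r}
\partial_b(r_m)=\begin{cases}y_mr_b+r_{m+b-q}y_q-r_{m+b}&\text{if $(m,b)$ carries,}\\ y_mr_b&\text{otherwise.}\end{cases}
\end{equation}
\end{Lemma}

\begin{proof}
We have $\partial_b(1)=0$. Subtracting (\ref{R1}) from (\ref{star}) gives
$$\partial_b(y_nu)=y_n\partial_b(u)+n\triangleleft(y_bu)-y_{n+b}u.$$
By (\ref{R2}), the last two terms give $r_{n+b-q}u$ if $(n,b)$ carries, and they cancel otherwise. This proves the first two assertions. For (\ref{partial-r}), note that $(q,b)$ always carries, and that $(m+q,b)$ carries exactly when $(m,b)$ does.
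\end{proof}

\subsection{Two spanning results}

\begin{Proposition}\label{span-I}
The space $W=y_q\bar\hh+\partial_1(\bar\hh)+\cdots+\partial_q(\bar\hh)$ contains $I$.
\end{Proposition}

\begin{proof}
Let $M=\{g\in\bar\hh:g\bar\hh\subset W\}$. This is a right ideal contained in $W$, and $y_q\in M$. It is stable under every $\partial_b$, because
$$\partial_b(g)v=\partial_b(gv)-g\,\partial_b(v).$$
We prove that $I\subset M$ by induction on the weight $w$. In what follows, $\equiv$ denotes congruence modulo $M$ between elements of weight $w$.

Let $\bar\hh_+$ be the span of the non-empty words. By the induction hypothesis, $M$ contains the elements of weight $w$ of $I\bar\hh_+$. Since $I$ is spanned by $I\bar\hh_+$, by $y_q$ and by the elements $ur_m$ with $u$ a word, it remains to show that $ur_m\equiv0$.

Let $v$ be a word, $n\geq1$ and $1\leq b\leq q$, with $vy_nr_b$ of weight $w$. The element $vr_n\in I$ has weight $w-b$, so it lies in $M$. Hence so does
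$$\partial_b(vr_n)=\partial_b(v)r_n+v\,\partial_b(r_n).$$
The first term lies in $I\bar\hh_+$. So does the term $vr_{n+b-q}y_q$ coming from (\ref{partial-r}), when it is present. We obtain
\begin{equation}\label{key}
vy_nr_b\equiv\begin{cases}vr_{n+b}&\text{if $(n,b)$ carries,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}

We now show that $ur_m\equiv0$ by induction on the length of $u$. Write $m=qk+b$ with $b=\langle m\rangle$, and agree that $y_0=1$. Then
$$ur_m\equiv uy_{qk}r_b.$$
This is trivial if $k=0$, and it follows from (\ref{key}) if $k\geq1$, since $(qk,b)$ carries.

Suppose that $u=1$. If $k=0$, then $r_b=\partial_b(y_q)\in M$. If $k\geq1$, then $y_{qk}\in I$ by (\ref{mod-J}), so that $y_{qk}r_b\in I\bar\hh_+$.

Suppose that $u=vy_j$. By (\ref{mod-J}) we have $y_jy_{qk}-y_{j+qk}\in J$, and therefore $ur_m\equiv vy_{j+qk}r_b$. By (\ref{key}) this is congruent to $0$ or to $vr_{j+m}$. As $v$ is shorter than $u$, the proof is complete.
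\end{proof}

\begin{Proposition}\label{span-J}
The span of the elements $\partial_q(u)*v$, with $u,v\in\bar\hh$, contains $J$.
\end{Proposition}

\begin{proof}
Since $\partial_q(u)=y_q*u-y_qu$, this span contains
$$B(u,v):=\partial_q(u*v)-\partial_q(u)*v=(y_qu)*v-y_q(u*v).$$
We have $B(u,1)=0$, and (\ref{star}) gives $B(u,y_nv)=y_nB(u,v)+r_n(u*v)$. Hence, for a word $v$,
$$B(u,vy_m)=vr_mu+\sum_{v=v'y_nv''}v'r_n(u*v''y_m).$$
Each $v'$ is shorter than $v$. By induction on the length of $v$, the span contains every $vr_mu$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
The element $D$ is transcendental over $\FF_p$. So the rank over $K$ of a matrix with entries in $\FF_p[D]$ is at least the rank of its reduction modulo $D$.

(1) By Corollary \ref{relations-hold}, the right-hand side is contained in $\Ker(L)$. By Proposition \ref{span-I}, its codimension in $\hh_w$ is at most the number $\delta_w$ of small words of weight $w$ not beginning with $y_q$. By Theorem \ref{basis}, the space $\Ker(L)$ is graded and has codimension $\delta_w$ in weight $w$. The two spaces are thus equal.

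(2) Let $R$ be the span of the elements $\partial_q(u)*v$. It is graded and contained in $\Ker(h)$. Let $U$ be the span of the small words. On $U$ the maps $h$ and $H$ coincide, so $U\cap\Ker(h)=0$ by Theorem A. By Proposition \ref{span-J}, the codimension of $R$ in each weight is at most the dimension of $U$ in that weight. Hence $\hh=U\oplus R$ and $R=\Ker(h)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The first assertion is Theorem \ref{main}(1), transported by $\alpha$. In weight $w>q$, let $u$ run through the basis symbols. The families then have $2^{w-b-1}$ members ($1\leq b\leq q$) and $2^{w-q-1}$ members respectively, which makes $2^{w-1}$ in all. If one family is omitted, at most $2^{w-1}-2^{w-q-1}$ elements remain. The kernel has dimension $2^{w-1}-\delta_w$. Finally $\delta_w=o(2^w)$, because $1-x-\cdots-x^q$ has no complex zero with $|x|\leq1/2$.
\end{proof}

\begin{proof}[Proof of Theorem D]
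Under $\alpha$, the fixed relations correspond to $\Ker(h)$. This is an ideal for $*$ and it contains every $u*v-u\sh v$. By Theorem \ref{main}(2), it is generated by these elements. Modulo this ideal, $\varrho\sh u$ is congruent to $\varrho\odot u$. The second assertion therefore follows from Theorem C.
\end{proof}

\subsubsection{Remark: products of three factors}
We have
$$\partial_q(u)*v=(y_q*u*v-y_q\sh u\sh v)-\big((y_q\sh u)*v-(y_q\sh u)\sh v\big).$$
So the fixed relations are linearly spanned by the differences between the two expansions of products of at most three factors. We do not know whether two factors suffice without regularisation.

\section{Uniqueness of the two products}\label{uniqueness}

\begin{proof}[Proof of Theorem B]
If $f(n)=cn$, the sums $H_f(u)$ form a basis of the quasi-symmetric functions in the algebraically independent elements $t_d^c/l_d$, and they multiply by $*$. If $f=c\kappa$, apply Theorem A and the substitution $t_d\mapsto t_d^c$.

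Conversely, suppose that $H_f$ is injective and that its image is closed under multiplication. After the automorphism $t_d\mapsto t_dl_d^{-q}$ of $K[t_0,t_1,\ldots]$, which affects neither property, we have
$$H_f(y_{n_1}\cdots y_{n_r})=H^\geq\big((f(n_1),n_1),\ldots,(f(n_r),n_r)\big).$$
By Theorem A the image of $H$ is graded by weights and patterns, and by Lemma \ref{pattern} every $H^\geq(\ba)$ is homogeneous. Moreover,
$$H^\geq\big((f(m)+f(n),m+n)\big)=H_f(y_my_n+y_ny_m)-H_f(y_m)H_f(y_n)$$
lies in the image of $H_f$. Taking homogeneous components gives the following.

\smallskip

$(\dagger)$ {\em Put $k=f(m)+f(n)$. Then $H^\geq((k,m+n))$ is a combination of sums $H_f(u)$, where $u$ is a word of weight $m+n$. If $k=0$, all the letters $y_j$ of $u$ have $f(j)=0$. If $k>0$, exactly one letter has $f(j)=k$ and the others have $f(j)=0$.}

\smallskip

Suppose first that $c=f(1)>0$, and that $f(j)=cj$ for $j\leq n$. Apply $(\dagger)$ to $(1,n)$. The only word that can occur is $y_{n+1}$, so $f(n+1)=c(n+1)$. By induction, $f(n)=cn$ for all $n$.

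Suppose from now on that $f(1)=0$. We proceed in three steps.

{\em Step 1: $f(n)=0$ if and only if $n\leq q$.} Let $2\leq n\leq q$, and assume that $f$ vanishes below $n$ but not at $n$. Then $(\dagger)$, applied to $(1,n-1)$, expresses $H(y_n)$ in terms of the images of other small words. This contradicts Theorem A. Hence $H_f=H$ on small words. If $f(n)=0$ for some $n>q$, then Lemma \ref{pattern} expresses $H_f(y_n)=H^\geq((0,n))$ in terms of the images of small words. This contradicts the injectivity of $H_f$.

{\em Step 2: each non-zero value $k$ of $f$ is taken exactly on $q$ consecutive integers.} Let $n_0$ be the least integer with $f(n_0)=k$. Consider the sums
$$F(u,n,v)=H^\geq(u,(k,n),v),\qquad u,v\text{ small words}.$$
By Theorem A and Lemma \ref{pattern}, those with $1\leq n\leq q$ are linearly independent and span all of them. Their values are linear combinations of the monomials $t_d^k$. The injective linear map $t_d^k\mapsto l_d^{1-n_0}t_d^k$ sends $F(u,n,v)$ to $F(u,n+n_0-1,v)$. So the sums with $n_0\leq n<n_0+q$ are linearly independent and span all those with $n\geq n_0$.

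Let $n_0<n<n_0+q$, and assume that $f$ takes the value $k$ on $n_0,\ldots,n-1$ but not at $n$. Then $(\dagger)$, applied to $(1,n-1)$, expresses $F(1,n,1)$ in terms of sums $F(u,j,v)$ with $n_0\leq j<n$. This is impossible, so $f=k$ on $n_0,\ldots,n_0+q-1$. By the spanning property and the injectivity of $H_f$, the value $k$ is taken nowhere else.

{\em Step 3: $f$ is a multiple of $\kappa$.} The intervals of Step 2 partition the integers greater than $q$. Hence $f=g\circ\kappa$, where $g$ is injective and $g(0)=0$. Put $c=g(1)$ and suppose that $g(i)=ci$ for $i\leq j$, where $j\geq1$. Apply $(\dagger)$ to $(qj+1,q+1)$. There is an $n\leq q(j+1)+2$ with $f(n)=c(j+1)$. Since $q\geq2$ we have $\kappa(n)\leq j+1$, and the induction hypothesis excludes $\kappa(n)\leq j$. Thus $g(j+1)=c(j+1)$.
\end{proof}

\section{Applications to linear relations}

\subsection{Products of two zeta values}
Let $1\leq m,n\leq q$. If $m+n\leq q$, the two products of $[m]$ and $[n]$ agree. Suppose that $m+n=q+j$ with $0<j<q$. Then
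$$y_m*y_n-y_m\sh y_n=y_jT(1)-y_{j+q}.$$
Recall that $T(1)=\alpha([q]+D[1,q-1])$. In the quasi-symmetric function attached to $y_jT(1)$, separate the terms with $d_1=d_2$ from those with $d_1>d_2$. One of the resulting sums cancels $y_{j+q}$, and the others have all their exponents at most $q$. By the proof of Proposition \ref{transfer},
\begin{equation}\label{depth-one}
[m]\odot[n]-[m]\sh[n]=[j,q]+D[j+1,q-1]+D[j,1,q-1].
\end{equation}
The case $(m,n)=(1,q)$ is the example of the introduction.

\subsection{Relations in small weights}
By Theorem \ref{basis}, the spaces of relations of weights $q$, $q+1$ and $q+2$ have dimensions $1$, $2$ and $5$. In weight $q$ the only relation is $\varrho$.

In weight $q+1$, a basis consists of $\varrho\sh[1]$ and of the case $j=1$ of (\ref{depth-one}), which reads
$$\zeta_A(1,q)+D\zeta_A(2,q-1)+D\zeta_A(1,1,q-1)=0.$$
This is Todd's relation \cite[(5.2)]{TOD}. Gezmi\c{s} and Pellarin obtain it in \cite[\S7]{GP} from a Hadamard product of polylogarithms. Here it is the first double shuffle relation.

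In weight $q+2$, a basis of $\Ker(L)$ is
$$T(y_2),\quad T(y_1y_1),\quad\partial_1(y_1y_q),\quad\partial_1(y_qy_1),\quad\partial_2(y_q).$$
Indeed, modulo $D$ these elements become $y_qy_2$, $y_qy_1y_1$, $y_1r_1$, $r_1y_1$ and $r_2$, which are linearly independent.

\begin{thebibliography}{99}

\bibitem{CHA} C.-Y. Chang. {\em Linear independence of monomials of multizeta values in positive characteristic.} Compos. Math. 150 (2014), 1789--1808.

\bibitem{CCM} C.-Y. Chang, Y.-T. Chen and Y. Mishiba. {\em On Thakur's basis conjecture for multiple zeta values in positive characteristic.} Forum Math. Pi 11 (2023), e26.

\bibitem{CHE} H.-J. Chen. {\em On shuffle of double zeta values over $\FF_q[t]$.} J. Number Theory 148 (2015), 153--163.

\bibitem{GP} O. Gezmi\c{s} and F. Pellarin. {\em Trivial multiple zeta values in Tate algebras.} arXiv:2008.07144.

\bibitem{HU} J. Hu. {\em Todd's relation conjecture and binary relations for multiple zeta values in positive characteristic.} arXiv:2609.08263.

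\bibitem{HHLL} J. Hu, H. Huang, L. Lai and K. Li. {\em $\FF_q$-linear relations among Thakur's multiple zeta values in positive characteristic.} arXiv:2608.26636.

\bibitem{IKZ} K. Ihara, M. Kaneko and D. Zagier. {\em Derivation and double shuffle relations for multiple zeta values.} Compos. Math. 142 (2006), 307--338.

\bibitem{IKLNP} B.-H. Im, H. Kim, K. N. Le, T. Ngo Dac and L. H. Pham. {\em Zagier--Hoffman's conjectures in positive characteristic.} Forum Math. Pi 12 (2024), e18.

\bibitem{IKN} B.-H. Im, H. Kim and T. Ngo Dac. {\em The threshold for linear independence of multiple zeta values in positive characteristic.} arXiv:2604.25451.

\bibitem{KNT} M. Kaneko, M. Noro and K. Tsurumaki. {\em On a conjecture for the dimension of the space of the multiple zeta values.} In: Software for Algebraic Geometry, IMA Vol. Math. Appl. 148, Springer, 2008, 47--58.

\bibitem{LAI} L. Lai. {\em A polynomial basis for the multizeta algebra in positive characteristic.} arXiv:2609.24773.

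\bibitem{NGO} T. Ngo Dac. {\em On Zagier--Hoffman's conjectures in positive characteristic.} Ann. of Math. 194 (2021), 361--392.

\bibitem{THA0} D. S. Thakur. {\em Function Field Arithmetic.} World Scientific, 2004.

\bibitem{THA1} D. S. Thakur. {\em Relations between multizeta values for $\FF_q[t]$.} Int. Math. Res. Not. (2009), 2318--2346.

\bibitem{THA2} D. S. Thakur. {\em Shuffle relations for function field multizeta values.} Int. Math. Res. Not. (2010), 1973--1980.

\bibitem{TOD} G. Todd. {\em A conjectural characterization for $\FF_q(t)$-linear relations between multizeta values.} J. Number Theory 187 (2018), 264--287.

\end{thebibliography}

\end{document}
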